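\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\bQ{\mathbb Q}
\def\bZ{\mathbb Z}
\def\bC{\mathbb C}
\def\cO{\mathcal O}
\def\cC{\mathcal C}
\def\cX{\mathcal X}
\def\cH{\mathcal H}
\def\fp{\mathfrak p}
\def\Fil{\mathrm{Fil}}
\def\Ainf{A_{\mathrm{inf}}}
\def\Acr{A_{\mathrm{cris}}}
\def\Bcr{B_{\mathrm{cris}}}
\def\BdR{B_{\mathrm{dR}}}

\begin{document}
\title[CM points]{Finiteness of CM points on the mirror quintic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that only finitely many members of the mirror quintic family have complex multiplication, in the sense that their Galois representations are potentially abelian and semisimple. This is the arithmetic form, for that family, of a prediction of Gukov and Vafa and of the Andr\'e--Oort conjecture for variations of Hodge structure. We prove the same for the Dwork families of degree $N$, for a set of odd $N$ of density one. These results follow from a $p$-adic finiteness theorem for one-parameter families with full symplectic monodromy. No bound is imposed on the degree or the ramification of the points.
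\end{abstract}

\maketitle

\section{Introduction and main result}

The Andr\'e--Oort conjecture describes the subvarieties of Shimura varieties on which CM points are Zariski dense, and it is now a theorem \cite{Ts,PST}. It has a conjectural extension to all variations of Hodge structure \cite{Kl}. For a variation on a curve, with non-constant period map, the extension predicts finitely many CM points unless the variation comes from a Shimura curve. For Calabi--Yau threefolds the scarcity of CM points was predicted by Gukov and Vafa \cite{GV}, in connection with rational conformal field theories. Much is known about special subvarieties of positive dimension \cite{BKU}, but those results do not reach isolated points. The proofs in the Shimura case use lower bounds for Galois orbits which are not available in general.

In this paper we treat the standard example, the mirror quintic, by a $p$-adic method. Let $K\subset\bC$ be a number field and $C$ a smooth geometrically connected curve over $K$. Let $f:X\to C$ be smooth and projective, and let $G$ be a finite group acting on $X$ over $C$. For an odd integer $w$ set $V=(R^wf_*\bQ)^G$. We call $V$ a {\it symplectic family} if its rank $n$ is at least $4$ and its monodromy group is Zariski dense in $Sp_n$. We call $x\in C(\overline K)$ a {\it CM point} if, for every prime $\ell$, the Zariski closure of the image of $\mathrm{Gal}(\overline K/K(x))$ in $GL(V_x\otimes\bQ_\ell)$ has a torus as identity component.

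For odd $N\geq5$ the {\it Dwork family} of degree $N$ is given by
$$X_\psi:\ \ x_1^N+\dots+x_N^N=\psi\,x_1\cdots x_N,\qquad \psi^N\neq N^N,$$
with $K=\bQ(\mu_N)$, $w=N-2$ and $G=\{(\zeta_i)\in\mu_N^N:\prod\zeta_i=1\}$. It is a symplectic family of rank $N-1$. For $N=5$ the space $V_\psi$ is the third cohomology of the mirror quintic. Our main result is:

\begin{theorem}\label{main}
The Dwork family of degree $5$ has only finitely many CM points. The same holds in any odd degree $N\geq 7$ for which there is a prime $p<N$, $p\nmid N$, such that $-1$ is not a power of $p$ modulo $N$.
\end{theorem}

The hypothesis holds for $N=7,9,11,13,15$. It also holds, with $p=2$, for every odd $N$ having a prime factor $\equiv7$ mod $8$, hence for a set of odd integers of density one.

Our definition of CM is the Galois-theoretic one. It is satisfied whenever a commutative semisimple algebra of dimension $n$ acts faithfully on $V_x$ through algebraic correspondences, or through absolute Hodge classes. Such an action by correspondences forces a complex point $x$ to be algebraic, since otherwise it would spread out and commute with a finite index subgroup of the monodromy. So Theorem \ref{main} shows unconditionally that only finitely many complex members have CM by algebraic correspondences. To deduce the statement for Hodge structures with commutative Mumford--Tate group one needs, for instance, the Hodge conjecture for $X_\psi\times X_\psi$. We do not prove that statement unconditionally.

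Theorem \ref{main} comes from a local result. Let $\fp\mid p$ be a good place for $V$, with model $\cC$ of $C$. Good places are defined in section \ref{good}, and almost all places are good. Call $x\in\cC(\overline{\bZ}_p)$ {\it locally CM} if an open subgroup of the Galois group of $K_\fp(x)$ acts on the $p$-adic \'etale fiber of $V$ through a torus. Call a point of the special fiber {\it isoclinic} if the crystalline fiber of $V$ there has a single slope.

\begin{theorem}\label{local}
Let $V$ be a symplectic family and $\fp$ a good place. The locally CM points of $\cC(\overline{\bZ}_p)$ lie in finitely many residue discs, and only finitely many of them have non-isoclinic reduction.
\end{theorem}

\begin{corollary}\label{global}
Assume in addition that $\cC$ is the complement of an \'etale divisor in a smooth proper curve over $\cO_\fp$, and that the local monodromy of $V$ at each puncture has infinite order. Then all but finitely many CM points have isoclinic reduction at every place above $\fp$. In particular, if $\cC(\overline{\mathbb F}_p)$ has no isoclinic point, there are only finitely many CM points.
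\end{corollary}

The method gives no finiteness inside isoclinic residue discs, so it does not settle the conjecture for all symplectic families.

Here is how the proof goes. If $x$ is locally CM and $\sigma$ is a Frobenius element over a fixed local field, then the crystalline Frobenius carries the Hodge filtration at $\sigma x$ to the one at $x$. This is an overdetermined system of arithmetic differential equations for $x$. For points of bounded ramification it defines an analytic subset of an affinoid surface, whose positive dimensional components lie in one algebraic curve. The main difficulty is unbounded ramification. Using $\Ainf$-cohomology we show that a highly ramified locally CM point has many inertial conjugates within a fixed distance less than $1$. This brings us back to an affinoid.

Several ideas are borrowed. Measuring the position of the Hodge filtration against its Frobenius transforms is how Buium constructs differential modular forms \cite{difmod}. Equations of this kind were used to prove finiteness theorems for unramified points in \cite{pjets,BP}. The separate treatment of ramified points follows the pattern of Coleman's work on torsion points \cite{Col}. For abelian varieties, the closest results are those of Dwork--Ogus \cite{DO} and Moonen \cite{Mo} on canonical lifts. Our last step, inside a single residue disc, is in the spirit of Lawrence--Venkatesh \cite{LV}.

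The paper is organized as follows. In section 2 we review complex period maps and prove a rigidity lemma. In section 3 we review their $p$-adic counterparts. In section 4 we construct the nearby conjugates. In section 5 we prove Theorem \ref{local} and Corollary \ref{global}. In section 6 we find primes at which the Dwork family has no isoclinic fiber; for the quintic the prime is $11$.

\section{Review of complex period maps}

Let $V$ be a symplectic family and let $(\cH,\nabla,\Fil)$ be its de Rham realization. In this section we work over $\bC$. A horizontal frame on the universal cover $\widetilde C$ gives the period map $\gamma:\widetilde C\to Fl$, where $Fl$ is a variety of flags in $\bC^n$. Since $w$ is odd the Hodge flag is non-trivial, so it is not fixed by $Sp_n$. Hence $\gamma$ is non-constant. Its differential is the Kodaira--Spencer map, which is algebraic and therefore vanishes at only finitely many points of $C$.

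Say that $x,x'\in C(\bC)$ have {\it isomorphic germs} if there is an isomorphism between their formal neighborhoods under which the two restrictions of $(\cH,\nabla,\Fil)$ become isomorphic.

\begin{lemma}\label{rigid}
\

1) An endomorphism of $\cH_x$ whose horizontal extension preserves $\Fil$ on the formal neighborhood of $x$ is a scalar.

2) The pairs with isomorphic germs are not Zariski dense in $C\times C$.
\end{lemma}

{\it Proof}. Each $\xi\in\mathfrak{gl}_n$ defines a vector field on $Fl$. Let $\mathfrak h$ be the set of $\xi$ such that $\xi(\gamma(y))\wedge\gamma'(y)=0$ for all $y\in\widetilde C$. By analytic continuation it is enough to check this on one formal neighborhood. The space $\mathfrak h$ is a Lie algebra containing the scalars. It is normalized by the monodromy, hence by $Sp_n$.

Write $\mathfrak{gl}_n=\bC\oplus\mathfrak{sp}_n\oplus\mathfrak q$. The three summands are irreducible and pairwise non-isomorphic, and $[\mathfrak q,\mathfrak q]=\mathfrak{sp}_n$. So if $\mathfrak h\ne\bC$ then $\mathfrak h\supset\mathfrak{sp}_n$, and the $Sp_n$-orbit of a general $\gamma(y)$ has dimension at most $1$. This is impossible, because $Sp_n$ fixes no non-trivial flag and, for $n\geq4$, has no subgroup of codimension $1$. Thus $\mathfrak h=\bC$, which gives 1).

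For 2) we may remove from $C$ the zeros of the Kodaira--Spencer map. Given $x$ and a basis $b$ of $\cH_x$, compute the period map in the horizontal frame extending $b$. Let $j_k(x,b)\subset Fl$ be the image of the $k$-th infinitesimal neighborhood of $x$. This defines an algebraic $GL_n$-equivariant map from the frame bundle of $\cH$ to the Hilbert scheme of $Fl$. Let $R_k$ be the set of pairs $(x,x')$ giving the same $GL_n$-orbit. It is a constructible equivalence relation and contains all pairs with isomorphic germs.

Suppose every $R_k$ is dense. Then each $R_k$ has a cofinite equivalence class, and we choose $x$ in all of these classes. Fix a horizontal frame and a local coordinate near $x$. Orbit maps are submersions, so for each $k$ there is a holomorphic germ $g(y)\in GL_n$ with $g(x)=1$ and $j_k(y)=g(y)j_k(x)$. Put $\xi=g'(x)$. Then $\xi(\gamma(x))=\gamma'(x)$.

If a function $h$ vanishes on the germ of $\gamma$, then $h(g(y)\gamma(z))$ vanishes to order $k+1$ at $z=x$, for all $y$ near $x$. Differentiating in $y$, we see that $(\xi h)(\gamma(z))$ vanishes to order $k+1$ at $x$. So the affine space of those $\xi$ which are tangent to $\gamma$ to order $k$ at $x$ and satisfy $\xi(\gamma(x))=\gamma'(x)$ is non-empty. These affine spaces decrease with $k$, so they have a common element. It is a non-scalar element of $\mathfrak h$, a contradiction.
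\qed

\medskip

Both assertions are algebraic, so they also hold over $\bC_p$.

\section{Review of $p$-adic period maps}

We denote by $v$ the valuation with $v(p)=1$, and we set $W=W(\overline{\mathbb F}_p)$. The valuation of a matrix is the least valuation of its entries.

\subsection{Good places}\label{good}
Let $\fp$ be a place of $K$, unramified over a prime $p\nmid|G|$, with completed ring of integers $\cO_\fp$. We call $\fp$ {\it good} if the following hold.

a) The family and the action of $G$ extend to a smooth projective $\cX\to\cC$, where $\cC$ is smooth over $\cO_\fp$ with geometrically irreducible special fiber.

b) All the sheaves $H^i_{dR}(\cX/\cC)$ are locally free. We continue to write $\cH$ for $H^w_{dR}(\cX/\cC)^G$.

c) For a local \'etale coordinate $t$, the lattice $\cH$ is not stable under all the operators $\nabla_{d/dt}^m/m!$.

Condition c) holds if the $p$-curvature of $\cH$ mod $p$ is non-zero. By Katz's formula expressing the graded $p$-curvature through the Kodaira--Spencer map \cite[Theorem 3.2]{Ka72}, almost all places are good.

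To prove Theorem \ref{local} we may pass to a finite open cover. So until the end of its proof we assume that $\cC$ is affine with an \'etale coordinate $t$, and that $\cH$ is free with a fixed basis. Let $S$ be the affinoid generic fiber of the $p$-adic completion of $\cC$. In each residue disc we fix an unramified point, its {\it center}. We denote by $\tau$ the difference between $t$ and its value at the center; it identifies the residue disc with the open unit disc.

\subsection{Parallel transport and Frobenius \cite{BO,Og}}\label{transport}
Let $A_m$ be the matrix obtained by applying $\nabla_{d/dt}^m/m!$ to the basis, and let $v(A_m)$ be its Gauss valuation. Since $\cH$ underlies a convergent $F$-isocrystal,
\begin{equation}\label{conv}
v(A_m)+mc\to\infty\quad\text{for every }c>0.
\end{equation}
For points $y,y'$ of one residue disc, with values in any complete valued extension of $W[1/p]$, parallel transport is
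$$P(y,y')=\sum_{m\geq0}A_m(y)\,(t(y')-t(y))^m:\ \cH_{y'}\to\cH_y.$$

Let $D$ be the $G$-invariant part of the $w$-th rational crystalline cohomology of the fiber over a point of $\cC(\overline{\mathbb F}_p)$. It is a $W[1/p]$-vector space with a semilinear Frobenius $\varphi$. For $x$ in the corresponding residue disc there are identifications $\cH_x\otimes\bC_p=D\otimes\bC_p$, compatible with $P$. We write $\Fil(x)$ for the resulting filtration of $D\otimes\bC_p$. For $\sigma$ in the inertia group,
\begin{equation}\label{inert}
\Fil(\sigma x)=(1\otimes\sigma)\Fil(x).
\end{equation}

Let $q=p^r$ be a power of the cardinality of the residue field of $\fp$. Let $\phi:S\to S$ be the lift of the $q$-power Frobenius with $\phi^*t=t^q$. There is a horizontal isomorphism $\Phi:\phi^*\cH\to\cH$ on $S$. Suppose $\sigma\in\mathrm{Gal}(\overline{\bQ}_p/K_\fp)$ induces the $q$-power map on $\overline{\mathbb F}_p$. Then $\sigma x$ and $\phi(x)$ lie in one residue disc, and the composite
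\begin{equation}\label{frob}
\cH_x\xrightarrow{\ \sigma\ }\cH_{\sigma x}\xrightarrow{P(\phi(x),\sigma x)}\cH_{\phi(x)}\xrightarrow{\ \Phi\ }\cH_x
\end{equation}
is the semilinear map $\varphi^r\otimes\sigma$ of $D\otimes\bC_p$.

\subsection{Lattices \cite{BMS}}\label{bms}
For $x\in\cC(\overline{\bZ}_p)$ let $T_x=H^w_{et}(X_x\otimes\overline{\bQ}_p,\bZ_p)^G$. By the crystalline comparison theorem we view $T_x$ as a subgroup of $D\otimes\Bcr$. Then
\begin{equation}\label{vcris}
T_x[1/p]=\Fil^0(D\otimes\Bcr)^{\varphi=1},\qquad T_{\sigma x}=(1\otimes\sigma)T_x,
\end{equation}
where the filtration is induced by $\Fil(x)$ and $\sigma$ is in the inertia group.

By b) the crystalline cohomology of the fibers is torsion free. So the following holds, by \cite[Theorems 4.28, 14.3, 14.5, 14.6]{BMS}. The $G$-invariant part $M_x$ of $H^w_{\Ainf}(\cX_x)$ is a finite free Breuil--Kisin--Fargues module, and inside $D\otimes\BdR$ one has
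$$M_x[1/\mu]=T_x\otimes\Ainf[1/\mu],\qquad M_x\otimes\BdR^+=D\otimes\BdR^+,$$
$$M_x\otimes\Acr=H^w_{cris}(\cX_x\otimes\cO_{\bC_p}/p\ /\Acr)^G.$$
Here $\mu=[\epsilon]-1$, with $\epsilon$ a compatible system of $p$-power roots of unity. Moreover, by Fargues' theorem, $M_x$ is determined by the pair $(T_x,D\otimes\BdR^+)$.

\subsection{Locally CM points}\label{cm}
Let $F$ be the compositum of $K_\fp$ and of all extensions of $\bQ_p$ of degree at most $n$. It is finite over $\bQ_p$. Let $e_F$ be its ramification index, and set $I=\mathrm{Gal}(\overline{\bQ}_p/F^{ur})$.

Let $x$ be locally CM. Every torus lies in a maximal one, so there is an \'etale $\bQ_p$-algebra $E$ of degree $n$ over which $T_x[1/p]$ is free of rank one, and whose action commutes with an open subgroup of the Galois group. Then $E$ acts on $(D,\varphi)$ and preserves $\Fil(x)$. We have $D\otimes\bC_p=\bigoplus_\iota D_\iota$, where $\iota$ runs through the homomorphisms $E\to F$ and $D_\iota$ is the corresponding eigenline. Each step of $\Fil(x)$ is a sum of some of these lines.

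The maps $1\otimes\sigma$ and $\varphi^r\otimes\sigma$ of section \ref{transport} commute with $E$. So they preserve each $D_\iota$ as soon as $\sigma$ fixes $F$. From (\ref{inert}) and (\ref{frob}) we get:

\begin{lemma}\label{equations}
Let $x$ be locally CM.

1) If $\sigma\in I$ then $\Fil(\sigma x)=\Fil(x)$.

2) If $\sigma\in\mathrm{Gal}(\overline{\bQ}_p/F)$ induces the $q$-power map on $\overline{\mathbb F}_p$, then the isomorphism $\Phi\circ P(\phi(x),\sigma x):\cH_{\sigma x}\to\cH_x$ identifies the Hodge filtrations.
\end{lemma}

\section{Construction of nearby conjugates}

All constants in this section are independent of the residue disc.

\subsection{Teichm\"uller points}
For real $s\geq1$ consider the valuation
$$v_s\Big(\sum_i p^i[a_i]\Big)=\min_i\,(i+s\,v(a_i))$$
on $\Ainf$, where $v(p^\flat)=1$. Let $\Omega_s$ be the completed fraction field and $\cO_s$ its valuation ring. Since $v_s(p-[p^\flat])\geq1$, the map $\Ainf\to\cO_s$ extends to $\Acr$.

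For $x\in\cC(\overline{\bZ}_p)$ choose a compatible system $\tau(x)^\flat$ of $p$-power roots of $\tau(x)$. Let $\tilde x$ be the $\Ainf$-point of the residue disc with $\tau(\tilde x)=[\tau(x)^\flat]$. Then $v_s(\tau(\tilde x))=s\,v(\tau(x))$. Also $[a]-[b]\equiv[a-b]$ mod $p$, so for $x,x'$ in one residue disc
\begin{equation}\label{scale}
v_s(t(\tilde x)-t(\tilde x'))=s\,v(t(x)-t(x'))\quad\text{if the right side is less than }1.
\end{equation}

\begin{lemma}\label{integral}
Let $x,x'$ lie in one residue disc and assume $T_x=T_{x'}$ in $D\otimes\Bcr$. Then $P(\tilde x,\tilde x')\in GL_n(\cO_s)$ for every $s\geq1$.
\end{lemma}

{\it Proof}. By section \ref{bms} we have $M_x=M_{x'}$, so $M_x\otimes\Acr=M_{x'}\otimes\Acr$ in $D\otimes\Bcr^+$. The point $\tilde x$ lifts $x$ mod $p$ to $\Acr$, so $M_x\otimes\Acr$ is the fiber of $\cH$ at $\tilde x$.

The embedding of this fiber in $D\otimes\Bcr^+$ is defined by applying a high power of Frobenius; cf.\ \cite[Proposition 13.21]{BMS}. After that, $\tilde x$ is congruent to the center modulo the divided power ideal, and one uses the Taylor isomorphism. Frobenius is horizontal, so over $\Omega_s$ the embedding is parallel transport from $\tilde x$ to the center. The same applies to $x'$. Hence $P(\tilde x,\tilde x')$ identifies the $\cO_s$-lattices $\cH_{\tilde x'}$ and $\cH_{\tilde x}$.
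\qed

\subsection{Points with the same lattice}
Varying $s$ rescales all distances. We use this to show that Lemma \ref{integral} leaves room for only boundedly many points that are far apart.

\begin{proposition}\label{cover}
There are $c_0>0$ and $N_1$ with the following property. Let $\Sigma\subset\cC(\overline{\bZ}_p)$ be a subset of one residue disc on which $T_x$ and $v(\tau(x))$ are constant. Then $\Sigma$ is covered by $N_1$ discs of the form $v(t-a)\geq c_0$.
\end{proposition}

{\it Proof}. By c) there is $m_0\geq1$ such that some entry of $A_{m_0}$ has Gauss valuation at most $-1$. Let $a_m$ be the entry of $A_m$ in the same position, and $g_m$ its Gauss valuation. Put $c=1/(8m_0)$. By (\ref{conv}) there is $m_1\geq m_0$ with $g_m+mc>0$ for all $m>m_1$.

For $m\leq m_1$ with $a_m\ne0$, let $k_m$ be the Weierstrass degree of $p^{-g_m}a_m$ on our residue disc. It is zero for all but finitely many discs. So there is $k\geq1$ with $k_m\leq k$ for all such $m$ and all discs. For a point $y$ over any valued extension we then have
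\begin{equation}\label{weier}
v(a_m(y))=g_m+k_m\,v(\tau(y))\quad\text{if }0<v(\tau(y))<1/k.
\end{equation}
Put $c_0=c/(k+1)$, and let $b$ be the value of $v(\tau(x))$ on $\Sigma$. If $b\geq c_0$, one disc suffices. Assume $b<c_0$.

\smallskip

{\it Claim 1. If $x,x'\in\Sigma$ and $\delta=v(t(x)-t(x'))$, then $\delta\leq kb$ or $\delta\geq c$.}

Suppose $kb<\delta<c$, and let $c/\delta<s<2c/\delta$. Then $s>1$ and $sb<2c/k<1/k$. Consider the entry
$$\sum_m a_m(\tilde x)\,(t(\tilde x')-t(\tilde x))^m$$
of $P(\tilde x,\tilde x')$ in $\Omega_s$. The terms with $m>m_1$ have positive valuation. By (\ref{scale}) and (\ref{weier}), the other non-zero terms have valuation $g_m+s(k_mb+m\delta)$. For $m=m_0$ this is at most $-1+2c+2cm_0<0$.

Since $\delta>kb$, the numbers $k_mb+m\delta$ are distinct. So for all but finitely many $s$ a single term has least valuation, and the sum has negative valuation. This contradicts Lemma \ref{integral}.

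\smallskip

{\it Claim 2. If $x_1,\dots,x_r\in\Sigma$ and $v(t(x_i)-t(x_j))\leq kb$ for $i\neq j$, then $r$ is at most a constant $N_1$.}

Take $s=c/(kb)>1$, and work over the completed algebraic closure of $\Omega_s$. The points $y_i=\tilde x_i$ satisfy $v(\tau(y_i))=c/k$, and $v(t(y_i)-t(y_j))\leq c$ for $i\neq j$. So the discs $B_i=\{v(t-t(y_i))\geq2c\}$ are disjoint and contained in $B=\{v(\tau)\geq c/k\}$.

Put $Y(y)=P(y_1,y)$. On the larger disc $\{v(\tau)\geq c/(2k)\}$ we have $v(Y)\geq-\beta$, where
$$\beta=-\min_m\big(v(A_m)+mc/(2k)\big)<\infty.$$
By the Schwarz lemma, an entry of $Y$ with supremum norm greater than $1$ on $B$ has at most $2k\beta/c$ zeros in $B$.

On $B_i$ we have $Y(y)=Y(y_i)P(y_i,y)$, and $Y(y_i)\in GL_n(\cO_s)$ by Lemma \ref{integral}. By (\ref{weier}),
$$v(a_{m_0}(y_i))+2cm_0\leq-1+c+2cm_0<0.$$
So some entry of $Y$ has supremum norm greater than $1$ on $B_i$, while its value at $y_i$ is integral. A function without zeros on a closed disc has constant absolute value, so this entry has a zero in $B_i$. Therefore $r\leq2k\beta n^2/c$, and Claim 2 follows.

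\smallskip

Choose a maximal family as in Claim 2. By Claim 1, every $x\in\Sigma$ satisfies $v(t(x)-t(x_i))\geq c\geq c_0$ for some $i$.
\qed

\subsection{Inertial conjugates}

\begin{proposition}\label{close}
For every $N_0\geq1$ there are $c_1>0$ and $e_0$ such that each locally CM point $x$ satisfies at least one of the following:

1) $[F^{ur}(x):F^{ur}]\leq e_0$;

2) the orbit $Ix$ contains more than $N_0$ points $x'$ with $v(t(x')-t(x))\geq c_1$.
\end{proposition}

{\it Proof}. Let $E$ be as in section \ref{cm}. By Lemma \ref{equations} and (\ref{vcris}), the operators $1\otimes\sigma$, $\sigma\in I$, preserve $T_x[1/p]$. They commute with $E$, so they define a homomorphism $\chi:I\to E^\times$ with $T_{\sigma x}=\chi(\sigma)T_x$. On the stabilizer of $x$, which is open, $\chi$ is the usual Galois action. So $\chi$ is continuous, and takes values in $\cO_E^\times$.

Let $I_1\subset I$ be the stabilizer of $T_x$. Its fixed field $L$ is a finite abelian extension of $F^{ur}$, whose group is a subquotient of $\cO_E^\times$. Proposition \ref{cover} applies to the orbit $I_1x$. Put $d=N_0N_1$. If this orbit has more than $d$ points, then one of the covering discs contains more than $N_0$ of them. After moving that disc by $I_1$ we may assume it contains $x$, and 2) holds.

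Otherwise the minimal polynomial $g$ of $t(x)$ over $L$ has degree at most $d$. Let $L'\subset L$ be generated over $F^{ur}$ by its coefficients, and let $\Delta=\mathrm{Gal}(L'/F^{ur})$. If $|\Delta|\leq N_0$, then 1) holds with $e_0=dN_0$.

Assume $|\Delta|>N_0$. Let $\Delta_i$ be the last ramification group, in the lower numbering, of order greater than $N_0$. The group $\Delta_i/\Delta_{i+1}$ is a subquotient of $\cO_E^\times$, and it either has order prime to $p$ or is killed by $p$. There are finitely many possible $E$ up to isomorphism, and $\cO_E^\times$ is the product of $\bZ_p^n$ with a finite group. So $|\Delta_i/\Delta_{i+1}|\leq\kappa$ for some $\kappa=\kappa(n,p)$, and $|\Delta_i|\leq\kappa N_0$.

Since $i$ is a jump of the filtration, the Hasse--Arf theorem \cite[IV, \S3]{Se} gives $i+1\geq[\Delta:\Delta_i]$. Hence, for $\sigma\in\Delta_i$ and integral $a\in L'$,
$$v(\sigma a-a)\geq\frac{i+1}{e_F|\Delta|}\geq\frac1{e_F\kappa N_0}=:c_2.$$
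It follows that $v((\sigma g)(t(x)))\geq c_2$. So $\sigma g$ has a root $t(x')$, with $x'\in Ix$, such that $v(t(x')-t(x))\geq c_2/d$. The polynomials $\sigma g$, $\sigma\in\Delta_i$, are distinct, monic and irreducible over $L$, so these roots are distinct. Thus 2) holds, and we may take $c_1=\min(c_0,c_2/d)$.
\qed

\section{Arithmetic differential equations for CM points}

\subsection{The solution sets}
By Lemma \ref{rigid} there is a polynomial $Q\in\cO_{\bC_p}[T,T']$, with non-zero reduction $\overline Q$, such that $Q(t(x),t(x'))=0$ whenever $x$ and $x'$ have isomorphic germs.

Let $q,\phi,\Phi$ be as in section \ref{transport}. We allow $q=1$, in which case $\phi$ and $\Phi$ are the identity. For rational $c>0$ consider
$$U_{q,c}=\{(x,x')\in S\times S:\ x'\text{ and }\phi(x)\text{ have the same reduction},\ v(t(x')-t(x)^q)\geq c\}.$$
It is the product of $S$ with a closed disc, hence an affinoid surface. On it we have the horizontal isomorphism
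$$\Theta=\Phi\circ P(\phi(x),x'):\ pr_2^*\cH\to pr_1^*\cH.$$
Let $Z_{q,c}\subset U_{q,c}$ be the closed analytic subset where $\Theta$ identifies the Hodge filtrations.

\begin{lemma}\label{noether}
All but finitely many points of $Z_{q,c}(\bC_p)$ satisfy $Q(t(x),t(x'))=0$.
\end{lemma}

{\it Proof}. The affinoid $Z_{q,c}$ has finitely many irreducible components. So it suffices to show that $Q$ vanishes on each one-dimensional disc $B$ embedded in $Z_{q,c}$, as such discs cover the smooth loci of the components of positive dimension.

Suppose one projection is constant on $B$. Then the other is not, and the pull-back of $\Fil$ along it is horizontal. This is impossible, since the Kodaira--Spencer map has finitely many zeros. So both projections are \'etale on $B$ outside a finite set. At the remaining points of $B$, the map $\Theta$ shows that $x$ and $x'$ have isomorphic germs. Hence $Q$ vanishes on $B$.
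\qed

\subsection{Finiteness}
\

\medskip

{\it Proof of Theorem \ref{local}}. We first bound the ramification. Apply Proposition \ref{close} with $N_0\geq\deg Q$, taking $c_1$ rational. Let $x$ be a locally CM point satisfying 2) of that proposition. By Lemma \ref{equations}, there are more than $N_0$ points $x'$ with $(x,x')\in Z_{1,c_1}$, and their coordinates $t(x')$ are distinct. So either $Q(t(x),T')$ is the zero polynomial, or one of these pairs is among the exceptions in Lemma \ref{noether}. This leaves finitely many $x$. From now on we may assume $[F^{ur}(x):F^{ur}]\leq e_0$.

Next we bound the number of residue discs. Choose $\sigma\in\mathrm{Gal}(\overline{\bQ}_p/F)$ inducing the $q$-power map on $\overline{\mathbb F}_p$, with $q>\deg Q$. The element $t(\sigma x)-t(x)^q$ has positive valuation and has degree at most $e_0^2$ over $F^{ur}$. So its valuation is at least $c=1/(e_Fe_0^2)$. By Lemma \ref{equations} we have $(x,\sigma x)\in Z_{q,c}$.

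By Lemma \ref{noether}, with finitely many exceptions $Q(t(x),t(\sigma x))=0$. Then the reduction of $t(x)$ is a root of $\overline Q(T,T^q)$, which is a non-zero polynomial because $q>\deg Q$. This proves the first assertion.

Finally, fix a residue disc for which $D$ is not isoclinic. Let $\varepsilon$ be the projector onto the part of $D$ of smallest slope. It is not a scalar, and it commutes with every endomorphism of $(D,\varphi)$. So if $x$ is locally CM, then $\varepsilon$ preserves each line $D_\iota$, and hence $\Fil(x)$.

The points under consideration lie in the closed disc $v(\tau)\geq1/(e_Fe_0)$. On this disc the condition that $\varepsilon$ preserve $\Fil(x)$ is analytic. By Lemma \ref{rigid} it does not hold identically. So it holds at only finitely many points.
\qed

\medskip

{\it Proof of Corollary \ref{global}}. Fix an embedding $\overline K\to\overline{\bQ}_p$ above $\fp$, and let $x$ be a CM point. We claim that $x\in\cC(\overline{\bZ}_p)$.

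Suppose instead that $x$ reduces to the boundary, and let $\ell\neq p$. By Abhyankar's lemma, the lisse sheaf $V\otimes\bQ_\ell$ on $\cC$ is tame along the boundary. On the punctured strict henselization at the reduction of $x$ it is therefore a representation of $\prod_{\ell'\neq p}\bZ_{\ell'}(1)$, with a generator acting as the local monodromy. A local equation of the boundary has positive valuation at $x$, so the inertia group of $K_\fp(x)$ maps onto an open subgroup of this product.

The local monodromy is quasi-unipotent of infinite order. So the Galois image at $x$ contains a non-trivial unipotent element, contrary to the definition of a CM point. This proves the claim.

Thus every CM point is locally CM. By Theorem \ref{local}, only finitely many have non-isoclinic reduction under our embedding. Adding their conjugates over $K$ gives the finite exceptional set.
\qed

\section{Application to the Dwork family}

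\subsection{Good places}
Let $N\geq5$ be odd. We use the following facts; cf.\ \cite[\S1]{HST} and \cite{Ka09}. The Dwork family has rank $N-1$, Hodge numbers all equal to $1$, and monodromy Zariski dense in $Sp_{N-1}$. The local monodromy is a transvection at the points $\psi^N=N^N$, and is maximally unipotent at $\infty$. Put $z=\psi^{-N}$ and $\theta=z\,d/dz$. Let $\omega$ be $\psi$ times the usual residue form on $X_\psi$. Over the function field, $\omega$ is a cyclic vector of $\cH$, annihilated by
$$\mathcal L=\theta^{N-1}-Nz\prod_{i=1}^{N-1}(N\theta+i).$$

Every place above a prime $p\nmid N$ is good, with $\cC=\mathrm{Spec}\,\cO_\fp[\psi,(\psi^N-N^N)^{-1}]$. Indeed, a) and b) hold because we have a smooth family of hypersurfaces.

To check c), apply $z^m(d/dz)^m/m!=\binom{\theta}{m}$ to the basis $\theta^i\omega$. The resulting matrix has no pole in $|z|<1$. Its value at $z=0$ is $\binom{J}{m}$, where $J$ is a nilpotent Jordan block, and this has an entry $\pm1/m$. So the Gauss norms of these matrices are unbounded, which means that the horizontal sections on the generic disc are not all bounded. This property is independent of the basis and of the \'etale coordinate, and it implies c).

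By Corollary \ref{global}, Theorem \ref{main} now follows from the next two propositions. We will use the Hasse--Witt invariant of $X_\psi$, which gives the action of Frobenius on the $G$-invariant line $H^w(X_\psi,\cO)$. It is the coefficient of $(x_1\cdots x_N)^{p-1}$ in the $(p-1)$-th power of the defining polynomial, namely
\begin{equation}\label{hw}
\sum_{0\leq k\leq(p-1)/N}\frac{(Nk)!}{k!^N}\,\psi^{p-1-Nk}\mod p.
\end{equation}
Where it is non-zero, $D$ has a slope $0$. The average slope is $w/2$, so such a point is not isoclinic.

\subsection{Small primes}

\begin{proposition}
Let $p<N$ be a prime not dividing $N$, such that $-1$ is not a power of $p$ modulo $N$. Then the Dwork family has no isoclinic point modulo $p$.
\end{proposition}

{\it Proof}. The invariant (\ref{hw}) equals $\psi^{p-1}$, so only the Fermat point $\psi=0$ remains. There $D$ is the sum of the eigenlines for the characters $(a,\dots,a)$ of $\mu_N^N$, with $0<a<N$.

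Let $H\subset(\bZ/N\bZ)^\times$ be generated by $p$, and let $\{\cdot\}$ denote the fractional part. By Stickelberger's theorem on Jacobi sums, the slopes are the averages over $h\in H$ of $N\{ha/N\}-1$. So if $D$ is isoclinic then
$$\sum_{h\in H}\big(\{ha/N\}-\tfrac12\big)=0\qquad(0<a<N).$$
Since $-1\notin H$, there is an odd character $\eta$ modulo $N$ which is trivial on $H$. Let $N'$ be its conductor. Take $a=bN/N'$, multiply by $\eta(b)$, and sum over $b\in(\bZ/N'\bZ)^\times$. We get $|H|\,B_{1,\eta}=0$. But the generalized Bernoulli number $B_{1,\eta}$ of a primitive odd character is non-zero.
\qed

\subsection{The quintic}

\begin{proposition}
The Dwork family of degree $5$ has no isoclinic point modulo $11$.
\end{proposition}

{\it Proof}. Let $p=11$. In $\mathbb F_{11}[\lambda]/(\lambda^2)$ set
$$b_k=\frac{\prod_{j=1}^{5k}(5\lambda+j)}{\prod_{j=1}^k(\lambda+j)^5},\qquad0\leq k\leq5.$$
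One computes
$$b_0=1,\quad b_1=-1,\quad b_2=1+9\lambda,\quad b_3=10\lambda,\quad b_4=5\lambda,\quad b_5=0.$$
The recurrence for the $b_k$ gives
$$\mathcal L\Big(\sum_{k<5}b_kz^{k+\lambda}\Big)=\lambda^4z^\lambda-(5+\lambda)^4b_5z^{5+\lambda}=0.$$
Taking the coefficient of $\lambda$, we get $\mathcal L(h_0\log z+h_1)=0$ in characteristic $11$, where $\log z$ is a symbol with $\theta\log z=1$ and
$$h_0=1-z+z^2,\qquad h_1=z^2(9+10z+5z^2).$$

The invariant (\ref{hw}) is $\psi^{10}-\psi^5+1$. So we need only consider the points with $\psi\neq0$ and $h_0(z)=0$. The roots of $h_0$ are simple. Also $h_1\equiv4z^2(z+1)$ mod $h_0$, and $h_0(-1)=3$, so $h_1$ does not vanish at them. Hence the Wronskian
$$\mathcal W=h_0(h_0+\theta h_1)-h_1\,\theta h_0$$
is non-zero at these points.

Let $\overline\cH$ be $\cH$ mod $p$, restricted to $\psi\neq0$. In the Jacobian ring we have $5x_j^5=\psi x_1\cdots x_5$, so its $G$-invariant part of degree $5i$ is spanned by $(x_1\cdots x_5)^i$. By Griffiths' description of the cohomology of a hypersurface, valid here since $p>5$, the classes $\omega,\theta\omega,\theta^2\omega,\theta^3\omega$ form a basis of $\overline\cH$. The first two span $\Fil^2$.

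The assignment $\theta^i\omega\mapsto\theta^i(h_0\log z+h_1)$ defines a horizontal map
$$\overline\cH\to\cO\log z\oplus\cO.$$
Its restriction to $\Fil^2$ has determinant $\mathcal W$. So on the open set $\mathcal W\ne0$, its kernel is a horizontal subbundle of rank $2$ complementary to $\Fil^2$.

The $p$-curvature $\nabla_\theta^p-\nabla_\theta$ is nilpotent \cite{Ka72}. In our basis its matrix is regular at $z=0$, with value $J^p-J=-J$. So generically it has a single Jordan block. Horizontal subbundles are stable under it, so there is only one of rank $2$. The kernel above is therefore the rank $2$ step $U$ of the conjugate filtration. We conclude that $U\cap\Fil^2=0$ at the points under consideration.

Fix such a point. By Mazur's theorem \cite[Theorem 8.26]{BOn}, the crystalline lattice in $D$ has bases $e_0,\dots,e_3$ and $f_0,\dots,f_3$ with $\varphi e_i=p^if_i$, such that modulo $p$
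$$\Fil^2=\langle e_2,e_3\rangle,\qquad U=\langle f_0,f_1\rangle.$$
Modulo $p$, the operator $p^{-1}\wedge^2\varphi$ sends $e_0\wedge e_1$ to $f_0\wedge f_1$ and kills the other basis vectors $e_i\wedge e_j$. Since $U\cap\Fil^2=0$, the coefficient of $e_0\wedge e_1$ in $f_0\wedge f_1$ is a unit. So this operator is not nilpotent modulo $p$, and $\wedge^2D$ has a slope equal to $1$. If $D$ were isoclinic, all slopes of $\wedge^2D$ would equal $3$.
\qed

\medskip

This completes the proof of Theorem \ref{main}.

\end{document}
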